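\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ea}{\overline{\mathbb{E}}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Sine}{\mathrm{Sine}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

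\title{Bulk Universality of Random Matrices\\ with General Dependent Entries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a general criterion for Wigner--Dyson statistics. Consider a real symmetric or
complex Hermitian random matrix with bounded second moments. Suppose that a typical entry
stays random when all the other entries are revealed, and that its conditional law is
asymptotically unchanged when one random row is hidden. Then the empirical gap statistics
are those of the GOE or the GUE. No independence, decay of correlations, invariance,
convexity or density is assumed. The second condition cannot be dropped, but without it
universality still holds after deleting a slowly diverging number of random rows and
columns. The new idea is to attach a ``force'' to an arbitrary matrix distribution, and to
show that it acts in the same way on neighboring eigenvalues.
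\end{abstract}

{\bf AMS Subject Classification (2020):} 60B20, 15B52, 82B44

\medskip
{\it Keywords:} universality, dependent entries, delocalization, loop equations.

\section{Introduction and the main results}

The two classical families of random matrices are the Wigner matrices, whose entries are
independent, and the invariant ensembles, whose density is proportional to
$e^{-\beta N\Tr V(H)/2}$. Here $N$ is the size of $H$, with $\beta=1$ for real symmetric and
$\beta=2$ for complex Hermitian matrices. Wigner's prediction is not restricted to these
families. It asserts that the eigenvalue gaps of any sufficiently disordered matrix
are described by the process $\Sine_\beta$, the bulk limit of the Gaussian ensembles.

For invariant ensembles this was first proved with orthogonal polynomials, see
\cite{Meh,DG}. Bourgade, Erd\H os and Yau gave a proof for all $\beta>0$, for convex $V$ in
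\cite{BEY1} and for regular non-convex $V$ in \cite{BEY2}. Proofs by transport followed
\cite{Shc,BFG}, and reached perturbative multi-matrix models \cite{FG}. For Wigner
matrices the proofs combine a local law with Dyson Brownian motion or moment matching
\cite{EY,TV}, and $2+\varepsilon$ moments are enough \cite{Agg}. This approach was
extended to entries with quickly decaying correlations in \cite{AEK,Che}, and to polynomial
decay in \cite{EKS}, which is the most general result on dependent entries known to us.
Recently Bourgade and Huang \cite{BH} proved that the loop equations characterize
$\Sine_\beta$, and verified them for Wigner matrices and regular graphs with the local
law as the main input. For regular graphs of fixed degree see \cite{OAI}.

Each of these results starts from a structure, such as an explicit density or approximate
independence, which allows one to locate the eigenvalues. In \cite{BEY2}, for instance,
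convexity is recovered by modifying the measure and is then used to prove rigidity. Our aim is
a criterion which requires no such structure, and which applies even when the density of
states cannot be computed. It involves only the law of one entry given the others.

Let $\beta\in\{1,2\}$ and let $H=H_N$ be a random matrix in the corresponding class. We write
\[
H=\operatorname{diag}(H_{11},\dots,H_{NN})+\frac1{\sqrt N}\sum_e x_e\Delta_e,\qquad
\Delta_e=\tau\,\be_a\be_b^*+\bar\tau\,\be_b\be_a^* ,
\]
where $e=(a,b,\tau)$ with $a<b$, and $\tau=1$ if $\beta=1$, $\tau\in\{1,\ii\}$ if $\beta=2$.
We say that the real coordinate $x_e$ lies in the rows $a$ and $b$. Let $Y$ be a random
variable which determines the diagonal of $H$. It may be the diagonal itself, or may carry
further information. Define
\[
\cF_e=\sigma(Y,\ x_f: f\ne e),\qquad \cF^{(a)}=\sigma(Y,\ x_f: f\text{ not in row }a),
\]
and let $\cF_e^{(a)}$ be generated by $Y$ and the $x_f$ with $f\neq e$ not in row $a$.
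Denote by $\nu_e$ and $\nu_e^{(a)}$ the conditional laws of $x_e$ given $\cF_e$ and
$\cF_e^{(a)}$. We measure the spread of a law $\nu$ by the truncated variance
\[
v(\nu)=\iint\frac{(x-y)^2}{1+(x-y)^2}\,\nu(\rd x)\nu(\rd y).
\]
The symbol $\Ea$ stands for the expectation combined with the uniform average over the
free indices $e,a,b$. Our assumptions are the following.
\begin{itemize}
\item[(A1)] {\it Second moment.} $\sup_N N^{-1}\E\Tr H^2<\infty$.
\item[(A2)] {\it A typical entry is not determined by the others.}
\[
\sup_{\delta>0}\ \limsup_{N\to\infty}\ \Ea\,\frac1{v(\nu_e)+\delta}<\infty .
\]
\item[(A3)] {\it One row does not matter.} For every $f\in C_c(\RR)$,
\[
\lim_{N\to\infty}\Ea\,\Big|\int f\,\rd\nu_e-\int f\,\rd\nu_e^{(a)}\Big|=0 .
\]
\end{itemize}
For a matrix of signs, (A2) holds if each sign has conditional probability at least $c>0$
given all the others. By Pinsker's inequality, (A3) holds if the mutual information between a
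typical entry and a typical row, given the rest, tends to zero. No rate is required.

Let $\lambda_1\le\dots\le\lambda_N$ be the eigenvalues of $H$, with orthonormal eigenvectors $u_i$.
Set $G(z)=(H-z)^{-1}$ and
\[
\rho_a(E)=\Im G_{aa}\Big(E+\frac{\ii}{N}\Big)\ \ge\ \frac N2\sum_{|\lambda_i-E|\le 1/N}|u_i(a)|^2 .
\]
The following a priori bound takes the place of rigidity. It is at once a Wegner estimate
and a delocalization estimate at the scale $1/N$, and it does not use (A3).

\begin{theorem}[Delocalization]\label{thm:deloc}
Assume (A1) and (A2). Then for every bounded interval $\cJ$,
\[
\lim_{M\to\infty}\limsup_{N\to\infty}\ \Ea\int_\cJ(\rho_a(E)-M)_+\,\rd E=0 .
\]
\end{theorem}

Since the density of states is unknown, we use observables which need no unfolding. A
{\it gap observable} is a bounded measurable function $O$ on $[0,\infty)^n$ which is continuous on
$(0,\infty)^n$ and satisfies $O(ty)=O(y)$ for $t>0$. Examples are functions of gap ratios, and
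functions of gaps divided by a local mean spacing. Put
\[
O(H)=\frac1N\sum_{i=1}^{N-n}O(\lambda_{i+1}-\lambda_i,\dots,\lambda_{i+n}-\lambda_{i+n-1}),
\]
and let $O_\beta$ be the expectation of $O$ on $n$ consecutive gaps of $\Sine_\beta$ under its
Palm measure. We can now state the main result.

\begin{theorem}[Bulk universality]\label{thm:main}
Assume (A1), (A2) and (A3). Then for every gap observable $O$,
\[
\lim_{N\to\infty}\E\,|O(H)-O_\beta|=0 .
\]
Moreover, if $E$ is uniform in a bounded interval and independent of $H$, then the point
processes $\sum_i\delta_{N(\lambda_i-E)}$ are tight, and every limit point is a $\Sine_\beta$
process with a random intensity $\varrho\ge0$.
\end{theorem}

Condition (A3) can fail only at a few steps when rows are deleted one after another. This
gives a result with no assumption on the dependence other than (A2). Let $H^{[k]}$ be
the minor obtained by deleting $k$ uniformly chosen rows and the same columns.

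\begin{theorem}[Universality of minors]\label{thm:minor}
Assume (A1) and (A2), and let $k_N\le N/2$ tend to infinity, arbitrarily slowly. Then for
every gap observable $O$,
\[
\lim_{N\to\infty}\frac1{k_N}\sum_{k=1}^{k_N}\E\,|O(H^{[k]})-O_\beta|=0 .
\]
\end{theorem}

The assumptions are immediate for a Wigner matrix with a fixed non-degenerate law of finite
variance for the $x_e$, to which any deterministic matrix satisfying (A1) may be added. The next
statement gives three less obvious illustrations.

\begin{corollary}\label{cor}
Theorem \ref{thm:main} applies to $H=X/\sqrt N$ in the following cases.
\begin{itemize}
\item[(i)] The coordinates and the diagonal entries of $X$ range over $\RR$, or all over $\ZZ$, with
weight $\exp(-\frac{\beta N}2\Tr V(H)-\sum_eW(x_e))$. Here $V,W\in C^2(\RR)$ have bounded
second derivatives, $V(x)\ge cx^2-C$ for some $c>0$, and $W\ge -C$.
\item[(ii)] $X_{ab}=X_{ba}=\omega_{(a,b)}$ for $a\le b$, where $\omega$ is a stationary real field
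on $\ZZ^2$ with $\E\omega_0^2<\infty$ and $\E\,v(\nu)^{-1}<\infty$, and $\nu$ is the law of
$\omega_0$ given the rest of the field.
\item[(iii)] $X$ is the adjacency matrix of a graph sampled with weight $\exp(N^2\sum_jc_jt_j)$,
where the $t_j$ are finitely many homomorphism densities and $c_j\in\RR$.
\end{itemize}
\end{corollary}

In (i) nothing is assumed about convexity or the equilibrium measure, and the ensemble
need not be invariant or continuous. Case (ii) includes the Ising model at every temperature,
the critical one included; such matrices were studied numerically in \cite{SSM}.

None of the three assumptions can be removed, see Section \ref{sec:examples}. Our conclusions
are averaged over the spectrum, and in this respect they are weaker than those
available for the special models quoted above. This is unavoidable, because (A1)--(A3) are not
affected by adding a bounded deterministic direct summand of size $o(N)$.

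The proof goes as follows. In Section 2 we construct from the laws $\nu_e$ a matrix $\Xi$, the
force, which plays the role of $V'(H)$ in an exact integration by parts formula. In
Section 3 we apply this formula to one row and prove Theorem \ref{thm:deloc}. In Section 4 we
deduce an integration by parts formula for resolvents at the scale $1/N$. Thanks to (A3), its
test functions may depend on $\Xi$. In Section 5 we test $\Xi$ against itself and find that
$(u_i,\Xi u_i)$ is locally constant in $i$, a form of quantum unique ergodicity in the
spirit of \cite{BY}. The force then drops out of the loop equations, and the theorem
of \cite{BH} identifies the limit. Section 6 contains the examples.

\section{Preliminary results}

\subsection{Resolvents, Herglotz functions}

We write $\av X=N^{-1}\Tr X$, and $(\cdot,\cdot)$ for the scalar product. Given a row $a$, let
$R(z)$ be the resolvent of the minor without row and column $a$, padded with zeros, and let
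$h=H\be_a-H_{aa}\be_a$. With
\[
g(z)=z-H_{aa}+(h,R(z)h),
\]
the Schur complement formulas read
\begin{equation}\label{schur}
G_{aa}=-\frac1g,\qquad G_{ba}=-G_{aa}(Rh)_b\quad(b\ne a),\qquad
G_{bc}=R_{bc}+\frac{G_{ba}G_{ac}}{G_{aa}} .
\end{equation}
The identity $\|G(z)y\|^2=\Im(y,G(z)y)/\Im z$ and its analogue for $R$ give, for $\Im z>0$,
\begin{equation}\label{ward}
\|R(z)h\|^2=\|R(\bar z)h\|^2\le\frac{\Im g(z)}{\Im z},\qquad
\sum_b|G_{bb}(z)-R_{bb}(z)|\le\frac1{\Im z}.
\end{equation}

A Herglotz function is a holomorphic function $F$ on the upper half plane $\CC_+$ with
$\Im F\ge0$, extended by $F(\bar z)=\overline{F(z)}$. By the Poisson formula, for any interval
$I$ with center $c_I$ and any $\eta>0$,
\begin{equation}\label{poisson}
\frac1\pi\int_I\Im F(x+\ii\eta)\,\rd x\le 2|I|\,\Im F(c_I+\ii\eta+\ii|I|).
\end{equation}
If $F(z)=\int(x-z)^{-1}\mu(\rd x)$ for a positive measure of mass $\|\mu\|$, then
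$\int\Im F(E+\ii\eta)\rd E=\pi\|\mu\|$. The weak type bounds for the Hilbert transform and the
maximal function \cite{Ste} give
\begin{equation}\label{weak}
|\{E:|F(E+\ii\eta)|>t\}|+|\{E:\sup_{y>0}\Im F(E+\ii y)>t\}|\le \frac{C\|\mu\|}t .
\end{equation}

\begin{lemma}\label{lem:harm}
Let $F$ be the Stieltjes transform of a finite positive measure $\mu$.
\begin{itemize}
\item[(a)] If $J$ is an interval of length $\eta=L/N$ with $L\ge1$, then for all $M>0$,
\[
\int_J\big(\Im F(x+\ii/N)-CLM\big)_+\rd x\le
C\Big(\frac1\pi\int_J\Im F(x+\ii\eta)\,\rd x-M\eta\Big)_+ .
\]
\item[(b)] If $\sup_{y\ge\eta}\Im F(E+\ii y)\le t$ for all $E$ in a set $\Omega$, then
\[
\int_\Omega|F(E+\ii\eta)|\,\rd E\le C\|\mu\|+C\sqrt{t\,|\Omega|\,\|\mu\|}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $P_y$ be the Poisson kernel. If $\pi^{-1}\int_J\Im F(x+\ii\eta)\rd x\le2M\eta$, then the left
side vanishes, by Harnack's inequality and $P_{1/N}\le LP_\eta$. In the opposite case we use that
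$\int_JP_{1/N}(x-x')\rd x\le C\int_JP_\eta(x-x')\rd x$ for all $x'\in\RR$.

(b) Up to sign, $\Re F(\cdot+\ii\eta)$ is the Hilbert transform of $f=\Im F(\cdot+\ii\eta)$. Take
the Calder\'on--Zygmund decomposition of $f$ at height $C_1t$. If $x$ lies in the double of a
selected interval $I$, then $\Im F(x+\ii\eta+\ii|I|)>t$, provided that $C_1$ is a large constant. So
$\Omega$ avoids these doubles, and the Hilbert transform of the bad part has norm at most
$C\|\mu\|$ in $L^1(\Omega)$. The good part has squared $L^2$ norm at most $Ct\|\mu\|$.
\end{proof}

\subsection{Integration by parts without a density}

The next construction is a truncated form of the zero bias transformation from Stein's method
\cite{GR}. The matrix $\Xi$ is a finite $N$ substitute for Voiculescu's conjugate variable \cite{Voi}.

\begin{lemma}\label{lem:stein}
Assume (A1) and (A2). Let $0<\delta<1$ and $r=4/\delta$. There are real random variables
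$|\xi_e|\le1/\delta$ and random positive measures $\gamma_e$ on $[-r,r]$, of mass $\sigma_e\le1$,
such that
\begin{equation}\label{stein}
\E\big[\xi_eF(x_e)\,\big|\,\cF_e\big]=\E\Big[\int F'(x_e+u)\,\gamma_e(\rd u)\,\Big|\,\cF_e\Big]
\end{equation}
for every $\cF_e$-measurable locally Lipschitz function $F$. With
$\Xi=N^{-1/2}\sum_e\xi_e\Delta_e$ we have
\begin{equation}\label{fisher}
\limsup_N\E\av{\Xi^2}\le C_0,\qquad \limsup_N\Ea(1-\sigma_e)\le C_0\delta,
\end{equation}
where $C_0$ does not depend on $\delta$. If (A3) holds, there are $\cF^{(a)}$-measurable matrices
$\Xi^{(a)}$, in the symmetry class of $H$, such that
\begin{equation}\label{stable}
\lim_N\Ea\av{(\Xi-\Xi^{(a)})^2}=0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\psi(t)=t/(1+t^2)$, and let $\vartheta$ be continuous with
$\one_{|x|\le1/\delta}\le\vartheta(x)\le\one_{|x|\le2/\delta}$. For a law $\nu$ write
$\tilde\nu=\vartheta\nu$ and $\tilde v=\iint(x-y)\psi(x-y)\tilde\nu(\rd x)\tilde\nu(\rd y)$, and define
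\[
\xi(x,\nu)=\frac{2\|\tilde\nu\|\,\vartheta(x)}{\tilde v+\delta}\int\psi(x-y)\,\tilde\nu(\rd y).
\]
Since $\psi$ is odd,
\[
\int\xi F\,\rd\nu=\frac{\|\tilde\nu\|}{\tilde v+\delta}\iint\psi(x-y)\big(F(x)-F(y)\big)
\tilde\nu(\rd x)\tilde\nu(\rd y)=\int\vartheta\,\rd\nu\int F'\,\rd\kappa_\nu ,
\]
where $\kappa_\nu$ is a mixture of uniform measures on subintervals of $[-2/\delta,2/\delta]$, with
total mass $\tilde v/(\tilde v+\delta)$. Set $\xi_e=\xi(x_e,\nu_e)$, and let $\gamma_e$ be
$\vartheta(x_e)\kappa_{\nu_e}$ translated by $-x_e$. This proves \eqref{stein}.

Write $\tilde v_e$ for the value of $\tilde v$ at $\nu_e$. From $\psi(t)^2\le t\psi(t)$ we get
\[
\E[\xi_e^2\,|\,\cF_e]\le\frac4{\tilde v_e+\delta},\qquad\text{and also}\qquad
1-\sigma_e\le\one_{|x_e|>1/\delta}+\frac{\delta}{\tilde v_e+\delta}.
\]
Now $\tilde v_e\ge v(\nu_e)-2\nu_e(|x|>1/\delta)$. By (A1), the event
$\nu_e(|x|>1/\delta)>\delta/4$ has averaged probability at most $C\delta$. Hence
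$\Ea(\tilde v_e+\delta)^{-1}\le\Ea(v(\nu_e)+\delta/2)^{-1}+C$, and \eqref{fisher} follows from (A2).

Let $\Xi^{(a)}$ have the coordinates $\xi(x_e,\nu_e^{(a)})$ outside row $a$, and zero in row $a$.
The function $\xi$ is bounded. It is continuous in $\nu$, uniformly in $x$, on the vaguely
compact space of measures of mass at most one. By (A3), the vague distance between $\nu_e$ and
$\nu_e^{(a)}$ tends to zero in probability. This gives \eqref{stable}.
\end{proof}

\subsection{The loop equations}

A Herglotz function is {\it particle-generated} if the measure in its integral representation
is a locally finite sum of unit point masses. For such a function $s$, put
\[
\Gamma(w,w')=\partial_{w'}\frac{s(w)-s(w')}{w-w'},
\]
extended holomorphically to $w=w'$. We will use the following result for $\beta=1,2$.

\begin{theorem}[Bourgade--Huang \cite{BH}]\label{thm:BH}
Let $\beta>0$ be rational, and let $s$ be a random particle-generated Herglotz function whose
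values have finite moments of all orders. Assume that for all $p\ge1$ and
$w_1,\dots,w_p\in\CC\setminus\RR$,
\[
\E\Big[\Big(s(w_1)^2+1+\frac{2-\beta}\beta s'(w_1)\Big)\prod_{j=2}^ps(w_j)
+\frac2\beta\sum_{j=2}^p\Gamma(w_1,w_j)\prod_{l\ne1,j}s(w_l)\Big]=0 .
\]
Then the poles of $s$ form the $\Sine_\beta$ process of intensity $1/\pi$.
\end{theorem}

\section{Delocalization}

\subsection{Outline of the main ideas}

We apply \eqref{stein} in row $a$ to a vector $\Phi(h)$. It is obtained by multiplying $h$, in
the eigenbasis of the minor, by the maximal function of the spectral measure of $\be_a$,
truncated at $2^n$. Each of the $n$ dyadic levels of this function contributes $O(1)$ to
$\|\Phi\|^2$, so the left side of \eqref{stein} is $O(\sqrt n)$. If the spectral measure gives mass
$p$ to the set where its density exceeds $2^n$, then each level contributes a multiple of $p$ to the
divergence of $\Phi$. Thus $p$ must be small. A similar count of levels underlies Zygmund's
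$L\log L$ theorem and the criterion for absolute continuity in \cite{PSZ}. We work at a scale
$L/N$ with $L$ large but fixed, where the jump of a single entry is negligible.

\subsection{The test vector}

Fix positive integers $A$ and $n$, and put $M=2^n$. The parameters $\delta$ and $L_0$ will be chosen
later, independently of $N$. Let $\eta$ be a power of two with $L:=N\eta\in[L_0,2L_0)$. Let $\cD$
be the set of dyadic intervals $I\subset[-A,A)$ with $\eta\le|I|\le1$. In this section the letter
$J$ is reserved for those of length $\eta$. For $I\in\cD$ define
\[
z_I=c_I+\ii\eta+\ii|I|,\qquad P_I=\frac1\pi\int_I\Im R(x+\ii\eta)\,\rd x,\qquad
t_I=\Im\frac{-1}{g(z_I)+\ii/M}\le M .
\]
Note that $0\le P_I\le1$ and that $P_I$ does not depend on $h$. The test vector is
\[
\Phi(h)=\sum_J\varphi_J(h)\,P_Jh,\qquad \varphi_J=\max_{I\supset J}t_I .
\]

\begin{lemma}\label{lem:norm}
We have $\|\Phi\|^2\le C(A+n)$.
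\end{lemma}

\begin{proof}
Let $\varphi=\sum_J\varphi_J\one_J$. The matrix $\sum_J\varphi_JP_J$ is a Poisson average of $\varphi$,
evaluated at the minor. By Jensen's inequality, $\|\Phi\|^2\le\sum_J\varphi_J^2(h,P_Jh)$.
The set $\{\varphi>T\}$ is a disjoint union of intervals $I$ with $t_I>T$. For these,
$\Im g(z_I)\le1/T$, so $(h,P_Ih)\le2|I|/T$ by \eqref{poisson}. The function $-1/(g+\ii/M)$ is the
Stieltjes transform of a probability measure. Harnack's inequality and \eqref{weak} then give
$|\{\varphi>T\}|\le\min(2A,C/T)$. Therefore
\[
\|\Phi\|^2\le\int_0^M2T\cdot\frac2T\min(2A,C/T)\,\rd T\le C(A+n).\qedhere
\]
\end{proof}

For $b\ne a$, write $\xi_b,\sigma_b$ for $\xi_e,\sigma_e$ when $x_e=\sqrt N\Re h_b$, and put $\sigma_a=0$. Let
$h^{b,u}=h+uN^{-1/2}\be_b$ and
\[
S_a=\frac1N\sum_b\sigma_b\sum_J(P_J)_{bb}\inf_{|u|\le r}\varphi_J(h^{b,u}).
\]

\begin{lemma}\label{lem:upper}
We have $\limsup_N\Ea S_a\le C\sqrt{A+n}+CM^2r^2/L_0$, where $C$ does not depend on $A,n,\delta,L_0$.
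\end{lemma}

\begin{proof}
Apply \eqref{stein} to $N^{-1/2}\Re\Phi_b$ and sum over $b\neq a$. The expectation of the left side is at most
$\E\|\Xi\be_a\|\|\Phi\|$. Its average over $a$ is at most $C\sqrt{A+n}$ for large $N$, by \eqref{fisher} and
Lemma \ref{lem:norm}. Let $\partial_b$ be the derivative in $\Re h_b$. On the right side, the terms in which
$\partial_b$ acts on $P_Jh$ contribute at least $\E S_a$. Almost everywhere we have
$|\partial_b\varphi_J|\le M^2\sum_{I\supset J}|\partial_bg(z_I)|$. So the other terms are bounded in absolute value by
\begin{equation}\label{err}
\frac{M^2}N\sum_J\sum_{I\supset J}\sum_b\alpha_{I,b}\,\alpha'_{J,b},
\end{equation}
where $\alpha_{I,b}$ and $\alpha'_{J,b}$ are the suprema of $|\partial_bg(z_I)|$ and $|(P_Jh)_b|$ over the
points $h^{b,u}$, $|u|\le r$. Put $\omega_I=\Im\big[(h,R(z_I)h)+r^2\av{R(z_I)}\big]$ and
$m=\|h\|^2+r^2$. Then, using \eqref{poisson} in the second line,
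\begin{align*}
\sum_b\alpha_{I,b}^2&\le C\|R(z_I)h\|^2+\frac{Cr^2}N\|R(z_I)\|_{\rm HS}^2\le\frac{C\omega_I}{|I|},\\
\sum_b(\alpha'_{J,b})^2&\le2(h,P_Jh)+2r^2\av{P_J}\le4\eta\,\omega_J .
\end{align*}
Moreover $\sum_{|I|=y}\omega_I\le Cm/y$, and each $I$ of length $y$ contains $y/\eta$ intervals $J$.
By the Schwarz inequality in $(J,b)$, the intervals $I$ of length $y$ contribute at most
$CM^2m/(N\sqrt{y\eta})$ to \eqref{err}. The sum over dyadic $y\ge\eta$ is at most $CM^2m/L$. Finally
$\Ea m\le Cr^2$ by (A1).
\end{proof}

\subsection{Proof of Theorem \ref{thm:deloc}}

Let $\mu_b(\rd x)=\pi^{-1}\Im G_{bb}(x+\ii\eta)\rd x$, a probability measure. For $1\le k\le n$, let
$\cI_k$ be the family of maximal intervals $I\in\cD$ with $\mu_a(I)>2^k|I|$, and let $U_k=U_k(a)$ be
their union. The sets $U_k$ decrease with $k$. Every $I\in\cI_k$ has a parent in $\cD$, so
\begin{equation}\label{cz}
\mu_a(I')\le2^{k+1}|I'|\quad\text{whenever } I\subset I'\in\cD,\ I\in\cI_k;\qquad 2^k|U_k|\le1 .
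\end{equation}

We first bound $\varphi$ from below. Let $I\in\cI_k$. By \eqref{poisson}, $\Im G_{aa}(z_I)\ge2^{k-1}$.
This means that $g(z_I)$ lies in the disc with center $\ii2^{-k}$ and radius $2^{-k}$. In
particular $\|R(z_I)h\|^2\le1/\eta$. Replacing $h$ by $h^{b,u}$ therefore moves $g(z_I)$ by at most
$2rL^{-1/2}+r^2L^{-1}$, which is at most $1/M$ if $L_0$ is large. After this replacement,
$g(z_I)+\ii/M$ lies in the disc with center $\ii(2^{-k}+M^{-1})$ and radius $2^{-k}+M^{-1}$. Hence
$t_I\ge2^{k-2}$, and $\varphi(h^{b,u})\ge\frac18\sum_k2^k\one_{U_k}$. We obtain
\begin{equation}\label{lower}
S_a\ge\frac18\sum_{k=1}^n2^k\sum_{I\in\cI_k}\frac1N\sum_b\sigma_b(P_I)_{bb}.
\end{equation}

Let $c=n^{-1/4}$. Call $I\in\cD$ {\it thin} if
\[
\frac1N\sum_b\min\big(\mu_b(I),2M|I|\big)<c|I| .
\]
This notion does not depend on $a$. A thin member of $\cI_k$ is contained in a maximal thin interval $I'$, and
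$\mu_a(I')\le2M|I'|$ by \eqref{cz}. Since the maximal thin intervals are disjoint,
\begin{equation}\label{thin}
\frac1N\sum_a\ \sum_{I\in\cI_k\text{ thin}}\mu_a(I)\le
\sum_{I'}\frac1N\sum_a\min\big(\mu_a(I'),2M|I'|\big)\le2Ac .
\end{equation}
If $I$ is not thin, then \eqref{ward} gives
\[
\frac1N\sum_b\sigma_b(P_I)_{bb}\ge\Big(c-2M\varepsilon_a-\frac1L\Big)|I|,\qquad
\varepsilon_a=\frac1N\sum_b(1-\sigma_b).
\]
We keep only these intervals in \eqref{lower}. By \eqref{cz} and \eqref{thin},
\[
\Ea S_a\ge\frac{cn}{16}\big(\Ea\mu_a(U_n)-2Ac\big)-n\Big(M\,\Ea\varepsilon_a+\frac1L\Big).
\]
Choose $\delta=1/(nM)$, and then $L_0\geq n M^2r^2$ large. Lemma \ref{lem:upper} and \eqref{fisher} yield
\[
\limsup_N\Ea\sum_J\big(\mu_a(J)-M\eta\big)_+\le\limsup_N\Ea\mu_a(U_n)\le C_An^{-1/4}.
\]
By Lemma \ref{lem:harm}(a),
$\limsup_N\Ea\int_{-A}^A(\rho_a-CL_0M)_+\rd E\le C_An^{-1/4}$. As $n$ is arbitrary, the theorem follows.
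\qed

\medskip
By \eqref{ward}, we also have $\Ea\sum_J|(P_J)_{bb}-\mu_b(J)|\le2A/L$. So the last step applies to the minor
as well, and gives
\begin{equation}\label{minorUI}
\lim_{M\to\infty}\limsup_N\ \Ea\int_\cJ\big(\Im R_{bb}(E+\ii/N)-M\big)_+\rd E=0 .
\end{equation}

\section{Integration by parts at the microscopic scale}

From now on we assume (A1)--(A3) and fix a bounded interval $\cJ$. We write $z_0=E+\ii/N$. Uniform
integrability and convergence in measure refer to the finite measure $\Ea\int_\cJ\rd E$.

\subsection{The effect of a single jump}

Let $x_e$ be a coordinate of the entry $(a,b)$. Denote by $h^u$ and $g^u$ the values of $h$ and $g$
for the matrix $H+uN^{-1/2}\Delta_e$, and put
\[
\Upsilon(u)=|R_{bb}(z_0)|^{1/2}+|(R(z_0)h^u)_b|+|(R(\bar z_0)h^u)_b| .
\]
In the next lemma we average over $a$ and over the coordinates in row $a$.

\begin{lemma}\label{lem:jump}
For fixed $r$ and $M$,
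\begin{equation}\label{jump}
\lim_N\frac r{\sqrt N}\,\Ea\int_\cJ\sup_{|u|\le r}\Big[\one_{|g^u(z_0)|\le2M}\,\Upsilon(u)^3\Big]\rd E=0 .
\end{equation}
\end{lemma}

\begin{proof}
Since $\|R(z_0)\|\le N$, we have $\Upsilon(u)\le(1+2r)\Upsilon(0)$, and $(h^u,\Im R(z_0)h^u)^{1/2}$
differs by at most $r$ from its value at $u=0$. So it is enough to show that
$N^{-1/2}\Upsilon(0)^3\to0$ in $L^1$ on the set $\{\Im g(z_0)\le C\}$, for any fixed $C$.

Let $X=|R_{bb}(z_0)|$ and $\kappa>0$. By \eqref{weak},
$N^{-1/2}\int X^{3/2}\one_{X\le\kappa N}\rd E\le C\sqrt\kappa$. If $X>\kappa N$, then the bound
$X^2\le N\Im R_{bb}$ shows that $\Im R_{bb}>\kappa^2N$ and
$N^{-1/2}X^{3/2}\le\kappa^{-1/2}\Im R_{bb}$. This part tends to zero by \eqref{minorUI}.

Now let $y=|(R(z_0)h)_b|$; the term with $\bar z_0$ is treated identically. For $T\ge1$ and
$z_T=E+\ii T/N$, the resolvent identity and \eqref{ward} give
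\[
y\le|(R(z_T)h)_b|+T\big(\Im R_{bb}(z_0)\,\Im g(z_0)\big)^{1/2},\qquad
\frac1N\int\|R(z_T)h\|^2\rd E=\frac{\pi\|h\|^2}T .
\]
With \eqref{minorUI}, this shows that $y^2$ is uniformly integrable on $\{\Im g(z_0)\le C\}$. On this set
$y/\sqrt N$ is bounded and tends to zero in measure. Hence $y^3/\sqrt N\to0$ in $L^1$ there.
\end{proof}

We now let $\delta=\delta_N$ in Lemma \ref{lem:stein} tend to zero so slowly that $\E\av{\Xi^2}$ stays
bounded, $\Ea(1-\sigma_e)\to0$, \eqref{stable} holds, and \eqref{jump} holds with $r=4/\delta_N$ for
every $M$. This fixes $\Xi$ for the rest of the proof. For an integer $K\ge1$, let $B$ and $B^{(a)}$ be
obtained by applying the function $x\mapsto\max(-K,\min(x,K))$ to $\Xi$ and $\Xi^{(a)}$. A Lipschitz
function of Hermitian matrices is Lipschitz in the Hilbert--Schmidt norm, so
\begin{equation}\label{Bstable}
\|B\|,\ \|B^{(a)}\|\le K,\qquad \Ea\av{(B-B^{(a)})^2}\to0 .
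\end{equation}

\subsection{Traceless vector fields}

For fixed $w\in\CC\setminus\RR$ write $G_w=G(E+w/N)$ and $s_N(w)=\av{G_w}$. A {\it coefficient} $\theta$ is a
fixed smooth compactly supported function of the variables $s_N(w)$ and $\Im\av{BG_w}$, where $w$
ranges over a nonempty finite set. All these variables are bounded by a constant times any one
$|s_N(w)|$, so it is enough to require compact support in one $s_N(w)$. Define the matrix $D$ by
$\rd\theta=-\Tr(D\,\rd H)$, where $H$ varies and $B$ is kept fixed. By the chain rule, $D$ is a linear
combination, with bounded coefficients, of matrices $N^{-1}G_w^2$ and $N^{-1}G_wBG_w$. For
\begin{equation}\label{Psi}
\Psi=N^{-1}G_wSG_{w'},\qquad S\in\{1,B\},
\end{equation}
we set
\begin{equation}\label{div}
\fD(\theta,\Psi)=\beta\theta\,\big(s_N(w)+s_N(w')\big)\av\Psi
+\frac{2-\beta}N\,\theta\,\av{\Psi(G_w+G_{w'})}+\frac2N\av{\Psi D}.
\end{equation}

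\begin{proposition}\label{prop:ibp}
Let $\Phi=\sum_k\theta_k\Psi_k$ be a fixed finite sum of such terms, and assume that $\av\Phi=0$
identically. Then
\[
\lim_N\ \E\int_\cJ\Big(\av{\Xi\Phi}+\sum_k\fD(\theta_k,\Psi_k)\Big)\rd E=0 .
\]
\end{proposition}

\begin{proof}
Call {\it word} of length $j$ a product $X=N^{1-j}G_{w_1}S_1G_{w_2}\cdots S_{j-1}G_{w_j}$ with
$\|S_i\|\le K$. We have $\|G_w\|\le CN$ and $\|G_w\be_p\|^2\le CN\rho_p$. Hence
\begin{equation}\label{words}
\|X\be_p\|^2+\|X^*\be_p\|^2\le CN\rho_p,\qquad\text{and}\qquad
|X_{pq}|\le C\sqrt{\rho_p\rho_q}\quad\text{if } j\ge2 .
\end{equation}
Note that $G_w-G_{w'}$ is a constant multiple of a word of length two. In this proof, entries of $G$ without an
argument are evaluated at $z_0$.

Let $\chi_a=\chi(G_{aa})$, where $0\le\chi\le1$ is smooth, equals one for $M^{-1}\le|z|\le M$, vanishes
unless $(2M)^{-1}\le|z|\le2M$, and satisfies $|\nabla\chi(z)|\le C/|z|$. By Theorem \ref{thm:deloc} and
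\eqref{weak},
\begin{equation}\label{epsM}
\epsilon(M):=\limsup_N\Ea\int_\cJ\rho_a\,\one_{|G_{aa}|\notin[1/M,M]}\,\rd E\longrightarrow0
\qquad(M\to\infty).
\end{equation}
Let $\zeta_a$ be the indicator of the event $\sup_{y\ge1/N}\Im\av{R(E+\ii y)}\le t$. It is
$\cF^{(a)}$-measurable, and $\int(1-\zeta_a)\rd E\le C/t$ by \eqref{weak}. We will let first $N$, then $t$, and
finally $M$ tend to infinity.

In Steps 1--3 we consider a single term $\theta\Psi$, {\it with $B$ replaced by $B^{(a)}$ everywhere}.
For a coordinate $x_e$ of the entry $(a,b)$, let $\partial_e$ be the derivative in the direction $\Delta_e$, and
put $F_e=(\Delta_e)_{ba}\,\chi_a\theta\,\Psi_{ab}$. Since $\zeta_a$ and $B^{(a)}$ do not depend on row $a$,
formula \eqref{stein} gives
\begin{equation}\label{row}
\E\,\zeta_a\chi_a\theta\,(\Psi\Xi)_{aa}=\frac1N\sum_{e\text{ in row }a}
\E\,\zeta_a\int(\partial_eF_e)\big(H+uN^{-1/2}\Delta_e\big)\,\gamma_e(\rd u).
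\end{equation}
We integrate this identity over $\cJ$ and average it over $a$.

\medskip\noindent
{\it Step 1. Removing the jump.} On the support of $\chi_a$, the formulas \eqref{schur} give, at the matrix
$H+uN^{-1/2}\Delta_e$,
\[
|G_{ab}|+|G_{ba}|\le C_M\Upsilon(u),\qquad \rho_b\le|G_{bb}|\le C_M\Upsilon(u)^2 .
\]
By \eqref{words}, an entry $X_{pq}$ of any word, with $p,q\in\{a,b\}$, is thus bounded by
$C_M\Upsilon(u)^l$, where $l$ is the number of its indices equal to $b$. Each derivative $\partial_e$
produces products of such entries, with one more index equal to $b$. Therefore
$|\partial_e^2F_e|\le C_M\one_{|g^u(z_0)|\le2M}\Upsilon(u)^3$. By \eqref{jump}, the integral in \eqref{row}
can be replaced by $\sigma_e\,\partial_eF_e(H)$ with a total error $o(1)$.

\medskip\noindent
{\it Step 2. Removing the weights.} Since $\partial_e\Psi=-G_w\Delta_e\Psi-\Psi\Delta_eG_{w'}$, we have
\[
\partial_eF_e=-\chi_a\theta\,\Psi_{aa}(G_{w'})_{bb}+Z_e,\qquad
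|Z_e|\le C_M\one_{\rho_a\le2M}\big(\rho_b+(|G_{ab}|+|G_{ba}|)\sqrt{\rho_b}\big).
\]
Theorem \ref{thm:deloc} implies $\Ea\int_\cJ(1-\sigma_e)\rho_b\,\rd E\to0$. By the Schwarz inequality and
\eqref{words}, also $\Ea\int_\cJ(1-\sigma_e)|Z_e|\rd E\to0$. For the other term, consider
\[
F(z)=\frac1N\sum_{e\text{ in row }a}(1-\sigma_e)G_{bb}(z).
\]
This is the Stieltjes transform of a positive measure whose mass tends to zero in mean. If
$\zeta_a=1$, then $\sup_{y\ge1/N}\Im F(E+\ii y)\le\beta(t+1)$ by \eqref{ward}. Moreover
$|F(E+w'/N)|\le C|F(z_0)|$. So Lemma \ref{lem:harm}(b) gives $\Ea\int_\cJ\zeta_a|F(E+w'/N)|\rd E\to0$.
As $\chi_a\theta\Psi_{aa}$ is bounded, we may replace $\sigma_e$ by $1$.

\medskip\noindent
{\it Step 3. Summing over the row.} The sums over the $\beta$ coordinates of one entry are
\[
\sum(\Delta_e)_{ba}(X\Delta_eX')_{ab}=\beta X_{aa}X'_{bb}+(2-\beta)X_{ab}X'_{ab},\qquad
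\sum(\Delta_e)_{ba}\Tr(D\Delta_e)=2D_{ba},
\]
where for $\beta=1$ we use that $D$ is symmetric, as are the resolvents. Adding the terms $b=a$ costs
$O_M(1/N)$. Hence the terms of $N^{-1}\sum_e\partial_eF_e$ in which $\chi_a$ is not differentiated sum to
$-\chi_a\fD_a+O_M(1/N)$, where
\[
\fD_a=\beta\theta\big((G_w)_{aa}\av\Psi+\Psi_{aa}s_N(w')\big)
+\frac{2-\beta}N\theta\big(\Psi(G_w+G_{w'})\big)_{aa}+\frac2N(\Psi D)_{aa}.
\]
Next, $|\partial_e\chi_a|\le C(|G_{ab}|+|G_{ba}|)\one_{|G_{aa}|\notin[1/M,M]}$ with $C$ independent of $M$. By
\eqref{words}, the remaining terms contribute at most $C\epsilon(M)+o(1)$.

For a vector $y$ put $\rho[y]=N^{-1}\|G(z_0)y\|^2$, so that $\int\rho[y]\rd E=\pi\|y\|^2$. We have
\begin{equation}\label{dom}
|\chi_a\fD_a|\le C_M,\qquad |(\Psi\Xi)_{aa}|\le C\sqrt{\rho_a\,\rho[\Xi\be_a]}.
\end{equation}
For fixed $M$, both $\chi_a\fD_a$ and $\chi_a\theta(\Psi\Xi)_{aa}$ are therefore bounded in $L^2$.
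This allows us to remove $\zeta_a$ by letting $t\to\infty$, and we arrive at
\begin{equation}\label{rowfinal}
\limsup_N\Big|\Ea\int_\cJ\chi_a\big(\theta(\Psi\Xi)_{aa}+\fD_a\big)\rd E\Big|\le C\epsilon(M).
\end{equation}

\medskip\noindent
{\it Step 4. Restoring $B$.} Let $\Pi$ be the spectral projection of $H$ on $[E-T/N,E+T/N]$, and
$\rho_T[y]=N^{-1}\|(1-\Pi)G(z_0)y\|^2$. The spectral theorem gives $\|(1-\Pi)G_w\|\le CN/T$ and
\[
\int\rho_T[y]\,\rd E\le\frac{2\|y\|^2}T,\qquad
\int\|\Pi(B-B^{(a)})\Pi\|^2_{\rm HS}\,\rd E\le2T\av{(B-B^{(a)})^2}.
\]
Suppose that one factor $B^{(a)}$ in a word $X$ is changed to $B$. Inserting $\Pi+(1-\Pi)$ on both sides of this factor, we see
that $(y,Xy')$ changes by at most
\[
C\big(\|\Pi(B-B^{(a)})\Pi\|+T^{-1}\big)\sqrt{\rho[y]\rho[y']}
+C\sqrt{\rho_T[y]\rho[y']}+C\sqrt{\rho[y]\rho_T[y']}.
\]
Let $N\to\infty$ and then $T\to\infty$, and use \eqref{Bstable}. The change tends to zero in
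measure for $y,y'\in\{\be_a,\Xi\be_a\}$. The same holds for $\av X$, by averaging over $y=y'=\be_b$.
The matrix $B^{(a)}$ enters \eqref{rowfinal} only through such quantities, because
$\Im\av{SG_w}=\Im w\,\av{N^{-1}G_wSG_{\bar w}}$. In view of the $L^2$ bounds, \eqref{rowfinal} holds
with $B$ in place of $B^{(a)}$.

\medskip\noindent
{\it Step 5. Removing the cutoff.} We sum \eqref{rowfinal} over the terms of $\Phi$. Here we use
$\av\Phi=0$, which gives
\[
\sum_k\theta_k(G_{w_k})_{aa}\av{\Psi_k}=\sum_k\theta_k\big((G_{w_k})_{aa}-G_{aa}\big)\av{\Psi_k}=O(\rho_a).
\]
All other terms of $\fD_a$ are $O(\rho_a)$ by \eqref{words}, since $s_N$ is bounded on the support
of $\theta$. These bounds do not depend on $M$. Together with \eqref{dom}, they show that
replacing $\chi_a$ by $1$ costs at most $C\epsilon(M)+C\epsilon(M)^{1/2}$. The average of $\fD_a$ over $a$
is $\fD(\theta,\Psi)$, and we conclude by \eqref{epsM}.
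\end{proof}

\section{Analysis of the local limit}

\subsection{Stationary limit points}

Let $E$ be uniform in $\cJ$. In this section $\E$ includes the average over $E$. Put
$y_i=N(\lambda_i-E)$ and $q_i=(u_i,Bu_i)\in[-K,K]$. The expected number of points $y_i$ in an
interval $I$ is at most $|I|/|\cJ|$, and $s_N(\ii)$ is tight by \eqref{weak}. So the Herglotz functions
$s_N$ and the marked point processes $\sum_i\delta_{(y_i,q_i)}$ are tight. Limits of this kind were
studied in \cite{AW}. We pass to a subsequence along which, for every $K$, they converge jointly in law
and the limit
\[
d_K=\lim_N\E\av{|\Xi-B|}
\]
exists. The sequence $d_K$ is nonincreasing and $\sum_Kd_K\le\sup_N\E\av{\Xi^2}$. Hence
\begin{equation}\label{dK}
\lim_{K\to\infty}Kd_K=0 .
\end{equation}
Expanding $\Xi-B$ in its eigenvectors, we also get, for $\Psi$ as in \eqref{Psi},
\begin{equation}\label{tail}
\int\big|\av{(\Xi-B)\Psi}\big|\,\rd E\le\frac{\pi\|S\|}{|\Im w\Im w'|^{1/2}}\av{|\Xi-B|}.
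\end{equation}

We denote the limit by $s$ and keep the notation $(y_i,q_i)$ for its points. Its law is translation
invariant. By the bound on the intensity, the sums $\sum_i\phi(y_i,q_i)$ converge jointly with $s_N$ for all
continuous $\phi=O((1+y^2)^{-1})$. In particular
\[
s(w)-s(w')=\sum_i\Big(\frac1{y_i-w}-\frac1{y_i-w'}\Big),\qquad
\Gamma(w,w')=\sum_i\frac1{(y_i-w)(y_i-w')^2},
\]
and $s$ is particle-generated. By the ergodic theorem, there are translation invariant random variables
$\varrho\ge0$ and $\bar q\in[-K,K]$ such that, for continuous $\phi=O((1+y^2)^{-1})$,
\begin{equation}\label{erg}
\frac1L\sum_i\phi\Big(\frac{y_i}L\Big)\to\varrho\int\phi,\qquad
\frac1L\sum_iq_i\,\phi\Big(\frac{y_i}L\Big)\to\bar q\varrho\int\phi
\end{equation}
in $L^1$ as $L\to\infty$. There are no points on the event $\varrho=0$. We also apply the ergodic theorem to the
bounded holomorphic function $1/(s+\ii)$, written as the Poisson integral of its values on $\Im w=1$.
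Its imaginary part is negative, so the limit is not zero. It follows that $s(\ii L)$ converges in probability to
a translation invariant random variable $s_\infty$, and $\Im s_\infty=\pi\varrho$.

\subsection{The force is locally constant}

\begin{lemma}\label{lem:que}
We have $\E\sum_{y_i\in[0,1]}(q_i-\bar q)^2\le CKd_K$, with $C$ independent of $K$.
\end{lemma}

\begin{proof}
Let $\phi(y)=2/((1+y^2)(4+y^2))$, and let $f\in C_c^\infty(\CC_+)$ with $0\le f\le1$. For finite $N$ and fixed
$L\ge1$ define
\[
\theta=f\big(s_N(\ii L)\big)f\big(2s_N(\ii L)-s_N(2\ii L)\big),\qquad
\bar q_L=\frac{\sum_iq_i\phi(y_i/L)}{\sum_i\phi(y_i/L)}
=\frac{\Im\av{B(2G_{\ii L}-G_{2\ii L})}}{\Im\av{2G_{\ii L}-G_{2\ii L}}}.
\]
Both $\theta$ and $\theta\bar q_L$ are coefficients, given by functions which do not depend on $L$. We apply
Proposition \ref{prop:ibp} to
\[
\Phi=\theta\,\frac LN\,(\Im G_{\ii L})(B-\bar q_L)(\Im G_{2\ii L}),
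\]
which is traceless by the choice of $\bar q_L$. In the eigenbasis of $H$, the trace of $(B-\bar q_L)\Phi$ is a sum
of nonnegative terms. Keeping the diagonal ones, we get
\begin{equation}\label{pos}
\av{\Xi\Phi}-\av{(\Xi-B)\Phi}=\av{(B-\bar q_L)\Phi}\ge\frac\theta L\sum_i(q_i-\bar q_L)^2\phi(y_i/L).
\end{equation}
By \eqref{tail}, $\limsup_N\E|\av{(\Xi-B)\Phi}|\le CKd_K$, uniformly in $L$ and $f$.

We next bound the terms \eqref{div}, multiplied by $L$, with $w=\pm\ii L$ and $w'=\pm2\ii L$. On the support of
$\theta$, the resolvents at these points satisfy $|\av G|\le C$, $\|G\|\le N/L$ and $\av{G^*G}\le CN/L$. So the second and third
terms contribute $O(1/L)$ and $O(1/L^2)$, with constants depending on $K$ and $f$. The first terms combine into bounded multiples of
\[
\theta\sum_i\frac{L\,(q_i-\bar q_L)}{(y_i-w)(y_i-w')}.
\]
This expression is bounded uniformly in $N$ and $L$. We let $N\to\infty$, and then $L\to\infty$. By \eqref{erg},
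$\bar q_L\to\bar q$ in probability on $\{\varrho>0\}$, and the expression tends to zero in probability.
We have shown that $\lim_L\limsup_N|\E\av{\Xi\Phi}|=0$.

We take the same limits in \eqref{pos}. The variables $L^{-1}\sum_i\phi(y_i/L)$ are uniformly integrable
by \eqref{erg}. So we may replace $\theta$ by $f(s_\infty)^2$ and $\bar q_L$ by $\bar q$. These are translation
invariant, hence
\[
\Big(\int\phi\Big)\ \E\,f(s_\infty)^2\sum_{y_i\in[0,1]}(q_i-\bar q)^2\le CKd_K .
\]
Finally we let $f$ increase to one on $\CC_+$.
\end{proof}

\subsection{Identification of the limit}

For a smooth function $\theta$ of finitely many values of $s$, define
\[
\cL_w\theta=\theta\big(\beta s(w)^2+(2-\beta)s'(w)\big)+2\sum_{w'}\frac{\partial\theta}{\partial s(w')}\Gamma(w,w').
\]
The derivatives are Wirtinger derivatives, and $s(w')$ and $s(\bar w')=\overline{s(w')}$ count as
separate variables.

\begin{lemma}\label{lem:loop}
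Let $\theta_k$ be finitely many coefficients which depend only on $s$. If $\sum_k\theta_k=0$ and
$\sum_k\theta_ks(w_k)=0$ identically, then $\E\sum_k\cL_{w_k}\theta_k=0$.
\end{lemma}

\begin{proof}
The field $\Phi=\sum_k\theta_kG_{w_k}=\sum_k\theta_k(w_k-w_1)N^{-1}G_{w_k}G_{w_1}$ is traceless. Its terms \eqref{div} add up to
$\sum_k\cL_{w_k}\theta_k$, evaluated at $s_N$, which is a bounded continuous function of $s_N$.
Put $\phi(y)=\sum_k\theta_k/(y-w_k)$. Then $|\phi(y)|\le C/(1+y^2)$, $\sum_i\phi(y_i)=0$, and
$\av{B\Phi}=\sum_iq_i\phi(y_i)$ is bounded. By Proposition \ref{prop:ibp}, \eqref{tail} and Lemma \ref{lem:que},
\[
\Big|\E\sum_k\cL_{w_k}\theta_k\Big|\le Cd_K+\Big|\E\sum_i(q_i-\bar q)\phi(y_i)\Big|
\le Cd_K+C\sqrt{Kd_K}.
\]
Neither the left side nor $C$ depends on $K$, so the claim follows from \eqref{dK}.
\end{proof}

\begin{proposition}\label{prop:sine}
Conditionally on $s_\infty$, the points $y_i$ form the $\Sine_\beta$ process of intensity $\varrho$.
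\end{proposition}

\begin{proof}
Let $\theta$ be a coefficient depending only on $s$, and let $0\le f\in C_c^\infty(\CC_+)$. Write
$s_\pm=s(\pm\ii L)$. We apply Lemma \ref{lem:loop} at the three points $w,\ii L,-\ii L$, with
\[
\theta_0=\theta f(s_+),\qquad \theta_\pm=\mp\,\theta_0\,\frac{s(w)-s_\mp}{s_+-s_-}.
\]
The two constraints hold, and
$\theta_0s(w)^2+\theta_+s_+^2+\theta_-s_-^2=\theta_0(s(w)-s_+)(s(w)-s_-)$. On the support of $\theta_0$, the
terms $s'(\pm\ii L)$ and all values of $\Gamma$ with an argument $\pm\ii L$ are $O(1/L)$. Letting $L\to\infty$,
we obtain, with $c=\Re s_\infty$,
\begin{equation}\label{loop}
\E\,f(s_\infty)\Big[\theta\Big(\beta(s(w)-c)^2+\beta\pi^2\varrho^2+(2-\beta)s'(w)\Big)
+2\sum_{w'}\frac{\partial\theta}{\partial s(w')}\Gamma(w,w')\Big]=0 .
\end{equation}

As in \cite{BMP}, the loop equation itself yields moment bounds. Write $s=s(w)$ and take
$\theta=\chi(s/T)\,\bar s^2(1+|s|^2)^{(p-3)/2}$, where $\chi\ge0$ is a smooth cutoff equal to one near the origin.
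Since $|s'(w)|+|\Gamma(w,w')|\le C|s|$, all terms in \eqref{loop} other than $\beta\theta s^2\ge0$ are bounded
by $C(1+|s|)^p$, uniformly in $T$. Thus
\[
\E f(s_\infty)|s|^{p+1}\le C\,\E f(s_\infty)(1+|s|)^p ,
\]
and all these moments are finite by induction. By dominated convergence, \eqref{loop} extends to polynomials $\theta$.

Since $f$ is arbitrary, the same identities hold conditionally on $s_\infty$, for almost every value in $\CC_+$.
This is true first for monomials at rational points, and then in general by linearity and continuity. Under the conditional law, the
function
\[
\tilde s(w)=\frac1{\pi\varrho}\Big(s\Big(\frac w{\pi\varrho}\Big)-c\Big),
\]
whose poles are the $\pi\varrho y_i$, satisfies the assumptions of Theorem \ref{thm:BH}.
\end{proof}

\medskip\noindent
{\bf Proof of Theorem \ref{thm:main}.} The second assertion is Proposition \ref{prop:sine}. For the first, let
$O_i$ be the $i$-th summand of $O(H)$, with $O_i=0$ for $i>N-n$, and take $\cJ=[-A,A]$. By (A1), the expected
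fraction of eigenvalues outside $[-A+1,A-1]$ is at most $CA^{-2}$. Integrating over $E$, we get
\[
\Big|\E\,O(H)-O_\beta-|\cJ|\,\E\sum_{y_i\in[0,1]}(O_i-O_\beta)\Big|\le CA^{-2}.
\]
The number of terms in the last sum is at most $2N^{-1}\sum_a\rho_a$, which is uniformly integrable by
Theorem \ref{thm:deloc}. The sum is an almost surely continuous function of the limiting configuration, since the
latter is either empty, or simple and unbounded. By Proposition \ref{prop:sine} and the scale invariance of
$O$, its expectation tends to zero. As $A$ is arbitrary, $\E\,O(H)\to O_\beta$ for every gap observable.

We apply this to the gap observable $O^{(\ell)}$ defined by
$O^{(\ell)}_i=|\ell^{-1}\sum_{j=0}^{\ell-1}O_{i+j}-O_\beta|$, and find
$\limsup_N\E|O(H)-O_\beta|\le O^{(\ell)}_\beta$. The process $\Sine_\beta$ is ergodic. For $\beta=1,2$ this follows
from the decay of its cluster functions \cite{Meh}; see also \cite{AS}. So its gap sequence is ergodic under the Palm measure, and
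$O^{(\ell)}_\beta\to0$ as $\ell\to\infty$. \qed

\medskip\noindent
{\bf Proof of Theorem \ref{thm:minor}.} We regard $(N/(N-k))^{1/2}H^{[k]}$ as a matrix of size $N-k$, and add the set
of deleted rows to $Y$. Assumption (A1) is clear. The kernel $(1+(x-y)^2)^{-1}$ is positive definite, so
$v$ is concave and $(v+\delta)^{-1}$ is convex. By Jensen's inequality, (A2) is inherited along any sequence $k\le N/2$.

Choose $e$ uniformly, and delete the rows which do not contain $e$ in a uniformly random order. Let $\nu_{e,k}$ be the
conditional law of $x_e$ given $Y$, the order, and the other coordinates which remain after $k$ deletions.
For $f\in C_c(\RR)$, the sequence $\int f\rd\nu_{e,k}$ is a reverse martingale. Let $(f_j)_{j\ge1}$ be uniformly dense in the
unit ball of $C_c(\RR)$. By the orthogonality of increments, the numbers
\[
\epsilon_N(k)=\sum_j2^{-j}\,\Ea\Big(\int f_j\,\rd\nu_{e,k}-\int f_j\,\rd\nu_{e,k+1}\Big)^2
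\]
have sum at most one. Hence $\epsilon_N(k)\le k_N^{-1/2}$ for all but $k_N^{1/2}$ values of $k$. Along any
sequence of such values the minors satisfy (A3), and Theorem \ref{thm:main} applies. \qed

\section{Examples}\label{sec:examples}

\noindent{\bf Proof of Corollary \ref{cor}.} In all cases $Y$ is the diagonal.

(i) Restricting to coordinates of size at most one, we see that the partition function is at least $e^{-CN^2}$. The lower
bounds on $V$ and $W$ then give $\E e^{c'\Tr X^2}\le e^{CN^2}$ for some $c'>0$, and (A1) follows from Jensen's inequality.
Let $H_t$ be $H$ with $x_e$ set to $t$, and let $P_t$ be its spectral resolution. The law $\nu_e$ has weight $e^{-U(t)}$, where
$U(t)=\frac{\beta N}2\Tr V(H_t)+W(t)$ and
\[
U''(t)=\frac\beta2\iint\frac{V'(\lambda)-V'(\lambda')}{\lambda-\lambda'}
\Tr\big(\Delta_eP_t(\rd\lambda)\Delta_eP_t(\rd\lambda')\big)+W''(t).
\]
The measure in this formula is positive and has mass two, so $|U''|\le C$. Consequently $\nu_e$ has a bounded density in the
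case of $\RR$, and atoms bounded away from one in the case of $\ZZ$. Thus $v(\nu_e)\ge c$, which gives (A2).

Let $H^0$ be $H$ with the off-diagonal entries of row and column $a$ set to zero. Define $U^0$ from $H^0$ as $U$ was
defined from $H$; it is $\cF_e^{(a)}$-measurable. We have $\|V'(H)-V'(H^0)\|_{\rm HS}\le C\|h\|$, so
$\Ea|(U-U^0)'(x_e)|^2\le C/N$. At a fixed point $z\notin\RR$, the resolvents of $H$ and $H^0$ differ by $O(1)$ in
the Hilbert--Schmidt norm. So their $2\times2$ blocks at the indices of $e$ differ by $o(1)$ in probability, and this
persists when $x_e$ is set to a fixed $t$. These blocks determine the Stieltjes transforms of the measures in $U''$ and
$(U^0)''$, and these measures are tight by (A1). Hence $(U-U^0)''(t)\to0$ in probability, boundedly. It follows that $U-U^0$ is asymptotically
constant on compact sets. Therefore $\nu_e$, conditioned on $[-T,T]$, is within $o(1)$ of an $\cF^{(a)}_e$-measurable law.
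Since $\Ea\nu_e(|x|>T)\le CT^{-2}$, we obtain (A3).

(ii) Assumption (A1) is clear. Fix $\ell$. For all but a fraction $o(1)$ of the pairs $(e,a)$, both $\cF_e$ and
$\cF_e^{(a)}$ contain the values of the field at all other sites within distance $\ell$ of $e$. By martingale convergence as
$\ell\to\infty$, both $\nu_e$ and $\nu_e^{(a)}$ approach in probability the law of $x_e$ given the entire rest of the field.
This gives (A3), and also $\lim_N\Ea(v(\nu_e)+\delta)^{-1}\le\E\,v(\nu)^{-1}$.

(iii) The entries are bounded, which gives (A1). The conditional log-odds of an edge are bounded, which gives (A2). They change by $O(1/N)$ when
all edges at a third vertex are erased, which gives (A3). \qed

\medskip
We finally show that each assumption is needed. The sum of a GOE matrix and $\operatorname{diag}(10a)_{a\le N}$ satisfies (A2) and
(A3), but its gap ratios stay in a compact subset of $(0,\infty)$. The direct sum of two independent GOE matrices of equal size
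satisfies (A1) and (A3), but has no level repulsion.

For (A3), let $H$ be the real symmetric matrix with Haar distributed eigenvectors and with the eigenvalues of an
independent GUE matrix. Its density $p$ is proportional to $\prod_{i<j}|\lambda_i-\lambda_j|\,e^{-N\Tr H^2/2}$, and
\[
\E\|\nabla\log p\|_{\rm HS}^2=\E\sum_i\Big(\sum_{j\ne i}\frac1{\lambda_i-\lambda_j}-N\lambda_i\Big)^2\le CN^3 .
\]
Indeed, with $N\lambda_i/2$ in place of $N\lambda_i$, this expectation is the kinetic energy of the Slater determinant of the first $N$
Hermite functions, which equals $N^3/4$. So the Fisher information $I_e$ of $\nu_e$ satisfies $\Ea I_e\le C$. The density of $\nu_e$ is at most
$\sqrt{I_e}$, whence $v(\nu_e)^{-1}\le C(1+I_e)$. Thus this real matrix satisfies (A1) and (A2), while its gaps follow
$\Sine_2$. By Theorem \ref{thm:minor}, they turn into those of $\Sine_1$ after the deletion of $k$ random rows and columns, for most
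$k\le k_N$, however slowly $k_N$ grows.

\end{document}
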